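\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calW}{\mathcal{W}}
\DeclareMathOperator{\divv}{div}

\title{Suppression of Chemotactic Singularity via Buoyancy\\ in the Plane and on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Keller-Segel equation coupled through buoyancy to Darcy's law in $\R^2$ and $\T^2$, where no bottom boundary stops the cells from falling. We prove global regularity for every mass and every gravity $g\neq0$. In the plane the density obeys $\|\rho(t)\|_{L^\infty}\le C(t^{-1}+g^{-2})$, with $C$ depending only on the mass, and the power of $g$ is optimal. Global regularity persists when the velocity is smoother than in Darcy's law by any order $\alpha<1$, and also for $\alpha=1$ once $|g|$ exceeds a threshold depending only on the mass. The proof uses a bounded, relative form of the potential energy to show that a collapsing cluster loses a definite amount of mass at each scale.
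\end{abstract}

\section{Introduction}
Let $\Omega$ be the plane $\R^2$ or the torus $\T^2=(\R/2\pi\Z)^2$. This paper concerns a population of chemotactic cells carried by a flow that is driven by their own weight:
\begin{equation}\label{eq:main}
\begin{cases}
\p_t\rho+u\cdot\nabla\rho-\Delta\rho+\divv(\rho\nabla c)=0,\qquad -\Delta c=\rho-\rho_m,\\
\Lambda^\alpha u+\nabla p=-g(\rho-\rho_m)(0,1)^T,\qquad \divv u=0,\\
\rho(0,x)=\rho_0(x)\ge0.
\end{cases}
\end{equation}
Here $\rho$ is the cell density, $c$ is the attractant, $u$ is the fluid velocity, $g\in\R$ is the strength of gravity, and $\Lambda=(-\Delta)^{1/2}$. On the torus $\rho_m$ is the mean of $\rho$, and $u$ has mean zero. In the plane $\rho_m=0$ and $c$ is the Newtonian potential of $\rho$. The case of main interest is $\alpha=0$, which is Darcy's law for a porous medium or a Hele-Shaw cell. As $\alpha$ increases to $2$, the law interpolates between Darcy flow and steady Stokes flow.

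For $g=0$ we are left with the model of Patlak \cite{Patlak} and Keller and Segel \cite{KS}. In the plane, its solutions are global exactly when the mass is at most $8\pi$ \cite{BDP,Wei}. Large masses also blow up in bounded domains and on the torus \cite{JL,KX}.

A prescribed flow can remove these singularities. Kiselev and Xu \cite{KX} proved this for strong mixing flows, and related results hold for shear flows \cite{BH}, hyperbolic flows \cite{HT}, and flows with small dissipation time \cite{IXZ}. In all these works the amplitude of the flow is chosen according to the initial datum.

Less is known when the cells generate the flow. For Navier-Stokes flow in $\R^2$, Wang, Wei and Zhang \cite{WWZ} proved global existence for masses up to $8\pi$, while Li and Zhou \cite{LZ} constructed blowup in $\R^3$. For arbitrary mass, Hu, Kiselev and Yao \cite{HKY} discovered that Darcy flow with any $g\ne0$ prevents blowup in the channel $\T\times[0,\pi]$. Kiselev and Sarsam \cite{KSa} extended this to a large class of bounded planar domains with connected horizontal cross-sections. Hu \cite{Hu} treated viscous flow in the channel, with buoyancy and viscosity large depending on the data. See also \cite{HK} for viscous flow with an absorbing boundary.

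The proofs in \cite{HKY,Hu,KSa} rest on the potential energy $\int x_2\rho\,dx$, whose role in porous media flow was exploited earlier in \cite{KY}. It is bounded because the domain has finite height, and its derivative contains a negative Sobolev norm of $\p_1\rho$. That norm must therefore be small on average, which makes the density nearly one-dimensional. This argument needs a floor on which the cells can spread out. In the plane the potential energy has no lower bound, and a collapsing cluster could fall to infinity in finite time. On the torus the potential energy is not defined. To our knowledge, whether buoyancy prevents blowup in these two domains has remained open. We show that it does.

\subsection{Main Theorems}
Regular solutions are defined in Section \ref{sec:lwp}. They are smooth for positive times.

\begin{thm}\label{thm:plane}
Let $\Omega=\R^2$, and let $\rho_0\in L^1\cap L^\infty$ be nonnegative with $\|\rho_0\|_{L^1}\le M$.
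\begin{enumerate}
\item If $0\le\alpha<1$ and $g\ne0$, then the regular solution of \eqref{eq:main} is global, and
\begin{equation}\label{est:main}
\|\rho(t)\|_{L^\infty}\le C(M,\alpha)\Big(\frac1t+|g|^{-\frac{2}{1-\alpha}}\Big)\qquad\text{for all }t>0.
\end{equation}
\item If $\alpha=1$, there is $g_0=g_0(M)$ such that for $|g|\ge g_0$ the regular solution is global, and $\|\rho(t)\|_{L^\infty}\le C(M)/t$ for all $t>0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:torus}
Theorem \ref{thm:plane} also holds for $\Omega=\T^2$, with $1/t$ replaced by $1+1/t$ in both estimates.
\end{thm}

The next statement shows that the form of \eqref{est:main} is sharp. It is proved in the appendix.

\begin{prop}\label{prop:sharp}
Let $\Omega=\R^2$, $0\le\alpha<2$, $M>8\pi$ and $A>0$. Suppose that every regular solution of mass $M$ satisfies $\|\rho(t)\|_{L^\infty}\le A/t+Z$ throughout its lifespan, for some $Z\in[0,\infty]$ and a given $g\neq0$. If $\alpha<1$, then $Z\ge C(A,M,\alpha)^{-1}|g|^{-2/(1-\alpha)}$. If $\alpha>1$, then $Z=\infty$.
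\end{prop}

\begin{rmk}
Apart from the domain, these results differ from \cite{HKY,Hu,KSa} in two respects. First, the bounds depend on the datum only through its mass, and their dependence on $g$ in the plane is optimal. Second, arbitrarily weak gravity suffices even when $u$ is smoother than $\rho$. The large coupling required in \cite{Hu} had suggested that equal regularity of $u$ and $\rho$ is important for this; see \cite[Section 1.3]{KSa}. We do not treat domains with boundary, so our theorems do not contain those results.
\end{rmk}

\subsection{Main Strategy of Proof}\label{subsect:strat}
Until Section \ref{sec:torus} we take $\Omega=\R^2$ and $0\le\alpha\le1$. We assume $M\ge1$ and, after a reflection in $x_2$, that $g>0$. If $\rho$ solves \eqref{eq:main}, then
\begin{equation}\label{eq:scaling}
\kappa^{-1}\rho\big(t/\kappa,\,x/\sqrt\kappa\big)\quad\text{solves \eqref{eq:main} with $g$ replaced by}\quad g_\kappa:=g\kappa^{\frac{1-\alpha}{2}}.
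\end{equation}
For $\alpha<1$, gravity is thus strong at high densities. The obstacle is that its leading effect on a cluster may be just a fast fall, which does not hinder collapse. Our point is that dilute cells cannot keep up with this fall.

\medskip\noindent\textbf{Step 1. Loss of Concentrated Mass.} For a density level $\kappa>0$, set
\[
\Phi_\kappa(t)=\int\Big(\rho-\kappa\log\big(1+\tfrac\rho\kappa\big)\Big)dx,\qquad H_\kappa(t)=\int\rho\log\big(1+\tfrac\rho\kappa\big)dx.
\]
The quantity $\Phi_\kappa$ is a smooth substitute for the mass above level $\kappa$. It lies in $[0,M]$ and is nonincreasing in $\kappa$. The entropy $H_\kappa$ is large when a definite mass sits far above that level.

\begin{prop}[Mass-Shedding Property]\label{prop:shed}
There is $C_*=C_*(M,\alpha)$, and for every $L\ge1$ there is $g_*=g_*(L,M,\alpha)$, with the following property. If $g_\kappa\ge g_*$ and a regular solution of mass at most $M$ satisfies $\rho\le L\kappa$ on $[t_0,t_1]$, $t_0>0$, then
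\begin{equation}\label{est:shed}
\Phi_\kappa(t_1)+\kappa\int_{t_0}^{t_1}\big(H_\kappa-C_*\big)\,dt\le\Phi_\kappa(t_0)+\frac{C_*}{g_\kappa}.
\end{equation}
\end{prop}

It is essential that $C_*$ does not depend on $L$. The proof adapts the two ingredients of \cite{HKY,Hu}. In place of the potential energy, we measure the height of the cells relative to the region where $\rho\gtrsim\kappa$. This functional is bounded, and its derivative still controls a mixing norm, now with a weight (Section \ref{sec:energy}). In place of the improved Nash inequality, we prove an inequality of Trudinger type (Section \ref{sec:static}). It says that a concentrated density either has large dissipation, or surrounds its core by a wide halo, which makes the weighted mixing norm very large.

Several further ideas are borrowed. Winkler \cite{Winkler} combined $\int\log(1+\rho)$ with the Moser-Trudinger inequality for a small-mass chemotaxis-fluid problem. That inequality is known to improve when the mass is spread out \cite{CL}. Our two-point functional is modeled on the interaction functionals of Glimm \cite{Glimm} and of Morawetz type \cite{CKSTT}.

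\medskip\noindent\textbf{Step 2. A Regularity Criterion.} A large value of $\rho$ must be preceded by concentration of mass at all earlier time scales. This follows from a quantitative version of the truncation argument of \cite{JL}, proved in Section \ref{sec:lwp}.

\begin{prop}\label{prop:criterion}
There are universal constants $\delta_0\in(0,1)$ and $C_1\ge1$ such that, for any regular solution of mass at most $M$ and any $0<t<T$ in its lifespan,
\[
\int\Big(\rho(t)-\frac{\delta_0}{M(T-t)}\Big)_+dx\le\delta_0\quad\Longrightarrow\quad\|\rho(T)\|_{L^\infty}\le\frac{C_1}{T-t}.
\]
\end{prop}

\noindent\textbf{Step 3. Conclusion.} By the two propositions, each dyadic time scale before a peak of $\rho$ costs a fixed amount of mass. Only boundedly many such scales are possible.

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Fix $\nu\in(0,1)$ so small that $\delta_0\log(1+\frac{\delta_0}{2M\nu})\ge C_*+1$, and put
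\[
J=\lfloor 2M/\nu\rfloor+1,\qquad L=2^{J+2}C_1/\nu,\qquad g_0=\max\{g_*(L,M,\alpha),\,2C_*/\nu\}.
\]
These numbers depend only on $M$ and $\alpha$. Let $N_g=g^{-2/(1-\alpha)}$ if $\alpha<1$. If $\alpha=1$, let $N_g=0$ and assume $g\ge g_0$.

Let $\rho_0\not\equiv0$, and let $T_1$ be any time in the lifespan. The ratio $\|\rho(t)\|_{L^\infty}/(t^{-1}+N_g)$ is continuous on $(0,T_1]$ and tends to $0$ as $t\to0$. It therefore attains its maximum $\Gamma$ at some time $T$. Put $N=\|\rho(T)\|_{L^\infty}=\Gamma(T^{-1}+N_g)$. By maximality, $\rho\le2N$ on $[T/2,T]$. Define
\[
\tau_j=2^{j+1}C_1/N,\qquad\kappa_j=\nu/\tau_j,\qquad0\le j\le J.
\]
Suppose that $\Gamma$ exceeds a sufficiently large constant $\Gamma_0(M,\alpha)$. Since $N\ge\Gamma/T$, we have $\tau_J\le T/2$. Since $N\ge\Gamma N_g$, we have $g_{\kappa_j}\ge g_0$ for all $j\le J$; for $\alpha=1$ this is our assumption. Also $2N=L\kappa_J\le L\kappa_j$. So Proposition \ref{prop:shed} applies at level $\kappa_j$ on $[T-\tau_{j+1},T-\tau_j]$ for each $j<J$.

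For $t$ in this interval we have $N>C_1/(T-t)$. By Proposition \ref{prop:criterion}, $\rho(t)$ has mass more than $\delta_0$ on the set where it exceeds $\frac{\delta_0}{M(T-t)}\ge\frac{\delta_0\kappa_j}{2M\nu}$. Hence $H_{\kappa_j}(t)\ge C_*+1$. The interval has length $\nu/\kappa_j$, so \eqref{est:shed} and $\kappa_{j+1}<\kappa_j$ give
\[
\Phi_{\kappa_j}(T-\tau_j)\le\Phi_{\kappa_j}(T-\tau_{j+1})-\nu+\frac\nu2\le\Phi_{\kappa_{j+1}}(T-\tau_{j+1})-\frac\nu2 .
\]
Summing over $0\le j<J$ yields $0\le M-J\nu/2$, which contradicts the choice of $J$. Thus $\Gamma\le\Gamma_0$ for every $T_1$. This is the asserted estimate, and global existence follows from Theorem \ref{thm:lwp}.
\end{proof}

\subsection{Organization of the Paper}
Section \ref{sec:prelim} collects notation and classical tools. Section \ref{sec:lwp} contains the local theory and the proof of Proposition \ref{prop:criterion}. The Trudinger-type inequality is proved in Section \ref{sec:static}, and Proposition \ref{prop:shed} in Section \ref{sec:energy}. Section \ref{sec:torus} treats the torus, and Section \ref{sec:disc} lists some remaining questions.

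\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and Conventions}
We write $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing and $b=u+\nabla c$ for the total drift. For a square $Q$, $v_Q$ is the average of $v$ over $Q$. Unless stated otherwise, $C$ denotes a constant that depends only on $M$ and $\alpha$ and may change from line to line. Any further dependence is displayed, as in $C(L)$. No constant depends on $g$.

We use Trudinger's inequality \cite{Trudinger} in its scale-invariant form. There is a universal $C_0\ge1$ such that for every square $Q$ and every nonconstant $v\in H^1(Q)$,
\begin{equation}\label{est:trud}
\frac1{|Q|}\int_Q\exp\bigg(\frac{(v-v_Q)^2}{C_0\|\nabla v\|_{L^2(Q)}^2}\bigg)dx\le C_0 .
\end{equation}

\subsection{The Velocity Law}
Eliminating the pressure from \eqref{eq:main} gives $u=g\nabla^\perp\Lambda^{-2-\alpha}\p_1\rho$, where $\nabla^\perp=(-\p_2,\p_1)$. In particular,
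\[
u_2=-g\calK\rho,\qquad\calK:=-\p_1^2\Lambda^{-2-\alpha},\qquad\langle f,\calK f\rangle=\|\Lambda^{-1-\alpha/2}\p_1f\|_{L^2}^2 .
\]
The last quantity is the analogue of the mixing norms in \cite{HKY} ($\alpha=0$) and \cite{Hu} ($\alpha=2$).

We need the following facts about homogeneous multipliers \cite{Stein}. For $0<\alpha<2$, $\calK$ is convolution with an even kernel, also denoted $\calK$, such that
\begin{equation}\label{est:kernel}
|\calK(z)|\le C|z|^{\alpha-2}.
\end{equation}
For $\alpha=0$, $\calK$ is a multiple of the identity plus a principal value convolution with an even kernel satisfying \eqref{est:kernel}, and
\begin{equation}\label{est:CZ}
\|\calK f\|_{L^q}\le Cq\|f\|_{L^q},\qquad2\le q<\infty.
\end{equation}
The multiplier that defines $u_1$ obeys the same bounds. Together with the kernel bound $C/|z|$ for $\nabla c$, they show that if $0\le\rho\le L$ and $\|\rho\|_{L^1}\le M$, then
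\begin{equation}\label{est:drift}
\|\nabla c\|_{L^\infty}\le C(L),\qquad\int\rho|u|^2dx\le C(L)g^2.
\end{equation}

\section{Local Well-Posedness and Regularity Criteria}\label{sec:lwp}
We call $\rho$ a \emph{regular solution} on $[0,T]$ if it is bounded, belongs to $C([0,T];L^1)$, belongs to $C^1((0,T];W^{k,q})$ for all $k\ge0$ and $1\le q\le\infty$, and solves \eqref{eq:main}.

\begin{thm}\label{thm:lwp}
Let $0\le\alpha<2$, and let $\rho_0\in L^1\cap L^\infty$ be nonnegative. Then \eqref{eq:main} has a unique maximal regular solution. It is nonnegative, conserves mass, and satisfies $\rho\le2\|\rho_0\|_{L^\infty}$ for $t\le(2\|\rho_0\|_{L^\infty})^{-1}$. If its lifespan $T_{\max}$ is finite, then $\|\rho(t)\|_{L^\infty}\to\infty$ as $t\to T_{\max}$.
\end{thm}

This is standard, and we only recall the argument. Fix a finite $q>\max\{2,\frac2{2-\alpha}\}$. Then $\|b\|_{L^q}\le C(1+|g|)\|\rho\|_{L^1\cap L^\infty}$, so $\rho b\in L^1\cap L^q$. The operator $\nabla e^{t\Delta}$ has norm $O(t^{-1/2})$ on $L^1$ and $O(t^{-1/2-1/q})$ from $L^q$ to $L^\infty$. Hence Duhamel's formula for $\p_t\rho-\Delta\rho=-\divv(\rho b)$ defines a contraction for a time that depends only on $g$, $\alpha$ and $\|\rho_0\|_{L^1\cap L^\infty}$. The map $\rho\mapsto b$ loses no derivatives, so parabolic bootstrapping gives smoothness. The pointwise bounds follow from the maximum principle for $\p_t\rho+b\cdot\nabla\rho-\Delta\rho=\rho(\rho-\rho_m)$.

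The last equation and $\divv b=-(\rho-\rho_m)$ also give, for $F\in C^{1,1}_{\rm loc}([0,\infty))$ with $F(0)=0$,
\begin{equation}\label{eq:renorm}
\p_tF(\rho)+\divv(bF(\rho))-\Delta F(\rho)=-F''(\rho)|\nabla\rho|^2+(\rho-\rho_m)\big(\rho F'(\rho)-F(\rho)\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
All constants in this proof are universal. By \eqref{eq:scaling} and a time shift, we may replace $[t,T]$ by $[0,1]$. Let $K=\delta_0/M\le1$ and $h=(\rho-K)_+$. We integrate \eqref{eq:renorm} with $F$ a mollification of $(s-K)_+$, for which $sF'-F\le K$. In the limit we get $\|h\|_{L^1}\le\delta_0+KM=2\delta_0$ on $[0,1]$.

Next take $F(s)=(s-K)_+^2$. Then $y=\|h\|_{L^2}^2$ satisfies
\[
y'+2\|\nabla h\|_{L^2}^2=\int(h^3+3Kh^2+2K^2h)\,dx.
\]
Recall the Gagliardo-Nirenberg and Nash inequalities
\[
\|h\|_{L^3}^3\le C\|h\|_{L^1}\|\nabla h\|_{L^2}^2,\qquad\|h\|_{L^2}^4\le C\|h\|_{L^1}^2\|\nabla h\|_{L^2}^2 .
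\]
For $\delta_0$ small they give $y'\le-y^2/C+3y+2$. Hence $y\le C$ on $[\frac12,1]$, and there $\|\rho\|_{L^2}^2\le2y+2KM\le C$.

We finish by Moser iteration. Let $y_q=\int\rho^qdx$ with $q=2^n\ge4$. On $[\frac12,1]$, identity \eqref{eq:renorm} and Ladyzhenskaya's inequality give
\[
y_q'+3\|\nabla\rho^{q/2}\|_{L^2}^2\le q\|\rho\|_{L^2}\|\rho^{q/2}\|_{L^4}^2\le\|\nabla\rho^{q/2}\|_{L^2}^2+Cq^2y_q .
\]
Nash's inequality for $\rho^{q/2}$ turns this into $y_q'\le-y_q^2/(Cy_{q/2}^2)+Cq^2y_q$. Let $Y_n$ be the supremum of $y_{2^n}$ on $[\frac34-2^{-n-1},1]$. An inequality $y'\le-y^2/Z_1+Z_2y$ on $[s_0,s]$ implies $y(s)\le Z_1(Z_2+(s-s_0)^{-1})$. Therefore $Y_n\le C4^nY_{n-1}^2$. Since $Y_1\le C$, the sequence $Y_n^{2^{-n}}$ is bounded, and so $\|\rho(1)\|_{L^\infty}\le C_1$.
\end{proof}

\section{Analysis of a Concentrated Density}\label{sec:static}
No evolution is involved in this section. Let $L\ge1$, and let $f\in H^1(\R^2)$ satisfy $0\le f\le L$ and $\|f\|_{L^1}\le M$. Put
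\[
v=\log(1+f),\qquad H=\int fv\,dx,\qquad D=\int|\nabla v|^2dx.
\]
With $C_0$ from \eqref{est:trud}, we fix the parameters
\[
\delta=\frac1{72C_0^2},\qquad\mu=\frac1{400C_0M^2},\qquad\beta=\max\Big\{\alpha-\frac{\mu\delta}2,\,0\Big\}.
\]
Thus $0\le\beta<1$ and $\beta\le\alpha$, and $\beta<\alpha$ unless $\alpha=0$. Define
\begin{equation}\label{def:a}
G(s)=\Big(\frac s{1+s}\Big)^2,\qquad w(s)=\big(L^{-1}+|s|\big)^{-\beta}e^{-|s|},\qquad a(z)=\Big(\int w(z-y_2)G(f(y))\,dy\Big)^{1/2}.
\end{equation}
Note that $G(s)\le\min\{1,s\}$ and $w(s)\le|s|^{-\beta}e^{-|s|}$. The function $a^2$ is a weighted area of the region $\{f\gtrsim1\}$ near the height $z$. Regarding $a$ as a function of $x_2$, we introduce the weighted mixing norm
\[
E=\langle af,\calK(af)\rangle=\|\Lambda^{-1-\alpha/2}\p_1(af)\|_{L^2}^2.
\]

\subsection{Preliminary Estimates}
The dissipation $D$ controls the regularity of the weight, uniformly in $L$.

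\begin{lem}\label{lem:holder}
For $z\in\R$ and $h>0$,
\[
|a(z+h)-a(z)|^2\le CD\min\{h^{2-\beta},h\}\le CDh^{2-\alpha}.
\]
\end{lem}
\begin{proof}
Let $\chi=f/(1+f)$, so that $|\nabla\chi|\le|\nabla v|$. Then $a(z)$ is the norm of $(y_1,s)\mapsto\chi(y_1,z-s)$ in $L^2(w(s)\,dy_1ds)$. By the triangle and Cauchy-Schwarz inequalities,
\begin{align*}
|a(z+h)-a(z)|^2&\le h\iint w(s)\int_0^h|\p_2\chi(y_1,z-s+\sigma)|^2d\sigma\,dy_1ds\\
&=h\int|\p_2\chi(y)|^2\int_0^hw(z+\sigma-y_2)\,d\sigma\,dy.
\end{align*}
The inner integral is at most $C\min\{h^{1-\beta},1\}$. The second inequality of the lemma holds because $\beta\le\alpha\le1$.
\end{proof}

The next lemma estimates the entropy on a single square.

\begin{lem}\label{lem:square}
Let $Q$ be a square of side $\ell$, and put $m_Q=\int_Qf$ and $D_Q=\int_Q|\nabla v|^2$. Then $e^{v_Q}\le1+m_Q/\ell^2$ and
\[
\int_Qfv\,dx\le m_Q(v_Q+1)+6C_0^2(m_Q+\ell^2)D_Q.
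\]
\end{lem}
\begin{proof}
The first claim is Jensen's inequality. For the second we may assume $D_Q>0$. Put $\sigma=v-v_Q$ and $X=\sigma^2/(2C_0D_Q)$. The set $\{\sigma\le1+4C_0D_Q\}$ contributes at most $m_Q(1+4C_0D_Q)$ to $\int_Qf\sigma$. On its complement we have $2\sigma\le X$ and $1\le2C_0D_QX\le2C_0D_Qe^X$. Hence, on that set,
\[
f\sigma\le e^{v_Q}e^{2\sigma}\le2C_0D_Q\,e^{v_Q}e^{2X}.
\]
By \eqref{est:trud}, its contribution is at most $2C_0^2D_Q\ell^2e^{v_Q}\le2C_0^2(\ell^2+m_Q)D_Q$.
\end{proof}

\subsection{A Trudinger-Type Inequality with a Mixing Norm}
\begin{prop}\label{prop:static}
There is $H_0=H_0(M,\alpha)$, independent of $L$, such that $H\ge H_0$ and $D\le3H$ imply $E\ge e^{\mu H/3}$. Consequently, for every $\eta>0$,
\begin{equation}\label{est:static}
3H\le D+\eta E+C(\eta).
\end{equation}
\end{prop}
\begin{proof}
Since $E\ge0$ and $3H\le\eta e^{\mu H/3}+C(\eta)$, the first statement implies the second. Assume therefore that $D\le3H$. Below, ``$H$ large'' always means larger than a constant depending only on $M$ and $\alpha$.

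\medskip\noindent\textbf{Step 1: Locating a core.} Consider the maximal dyadic squares $Q$ satisfying both $|Q|\le\delta$ and $m_Q\le\delta$. They tile the plane, because $f$ is bounded. Summing Lemma \ref{lem:square} over them and using $12C_0^2\delta=1/6$, we obtain
\[
H\le\sum_Qm_Qv_Q+M+\frac D6\le\sum_Qm_Qv_Q+M+\frac H2 .
\]
So for $H>4M$, one of these squares satisfies
\[
v_Q\ge V:=\frac H{4M}.
\]
Fix it and let $\ell$ be its side. From $e^V\le1+\delta/\ell^2$ we get $\ell^2\le e^{-V}$. For $H$ large, the dyadic parent $S$ of $Q$ then has area $4\ell^2\le\delta$, and maximality forces $m_S>\delta$. Jensen's inequality on $S$ gives $H\ge\delta\log(\delta/4\ell^2)$. Thus
\begin{equation}\label{est:ell}
\tfrac12\sqrt\delta\,e^{-H/(2\delta)}\le\ell\le e^{-H/(8M)}.
\end{equation}
Moreover $\delta<4\ell^2L$. Since $H\le M\log(1+L)$, we have $L\ge1/\delta$ for $H$ large, and hence $L^{-1}\le2\ell$.

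\medskip\noindent\textbf{Step 2: The core has a wide halo.} Let $j=\lfloor\mu H\rfloor\ge1$, and let $R$ be the $j$-th dyadic ancestor of $Q$. Its side $r=2^j\ell$ is at most $1$, by \eqref{est:ell} and $\mu\le1/(8M)$. Jensen's inequality on $Q$ and \eqref{est:trud} on $R$ give
\[
\exp\Big(\frac{(v_Q-v_R)^2}{C_0D}\Big)\le\frac1{|Q|}\int_R\exp\Big(\frac{(v-v_R)^2}{C_0D}\Big)dx\le4^jC_0 .
\]
For $H$ large this implies $(v_Q-v_R)^2\le6C_0\mu H^2\le V^2/4$, so $v_R\ge V/2$. By the Poincar\'e and Chebyshev inequalities,
\[
|R\cap\{v\le1\}|\le\frac{Cr^2D}{(V/2-1)^2}\le\frac{r^2}2
\]
for $H$ large. On the rest of $R$ we have $f\ge1$, and so $G(f)\ge1/4$.

Let $x^*$ be the center of $S$ and $I=[x_2^*-2\ell,x_2^*+2\ell]$. For $z\in I$ and $y\in R$ we have $|z-y_2|\le2r$. As $L^{-1}\le r\le1$, it follows that $w(z-y_2)\ge e^{-2}(3r)^{-\beta}$. Therefore
\begin{equation}\label{est:a0}
a_0^2:=\min_Ia^2\ge C^{-1}r^{2-\beta}\ge C^{-1}2^j\ell^{2-\beta}.
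\end{equation}
By Lemma \ref{lem:holder}, the square of the oscillation of $a$ on $I$ is at most $CH\ell^{2-\beta}\le CH2^{-j}a_0^2$. For $H$ large we conclude that $a_0\le a\le2a_0$ on $I$.

\medskip\noindent\textbf{Step 3: Lower bound for the mixing norm.} Choose $\varphi_1\in C_c^\infty(\R)$, depending only on $M$, with $\varphi_1'=1$ on $[-1,1]$ and $\varphi_1'\ge-\delta/(4M)$ everywhere. Choose $\varphi_2\in C_c^\infty((-2,2))$ with $0\le\varphi_2\le1$ and $\varphi_2=1$ on $[-1,1]$. Set
\[
\varphi(x)=\ell\,\varphi_1\Big(\frac{x_1-x_1^*}\ell\Big)\varphi_2\Big(\frac{x_2-x_2^*}\ell\Big).
\]
Then $\p_1\varphi$ equals $1$ on $S$, vanishes for $x_2\notin I$, and is at least $-\delta/(4M)$ everywhere. Since $f\ge0$,
\[
\langle af,\p_1\varphi\rangle\ge a_0\delta-2a_0\cdot\frac\delta{4M}\cdot M=\frac{a_0\delta}2 .
\]
On the other hand, by duality and interpolation,
\[
\langle af,\p_1\varphi\rangle^2\le E\,\|\Lambda^{1+\alpha/2}\varphi\|_{L^2}^2\le E\,\|\nabla\varphi\|_{L^2}^{2-\alpha}\|\Delta\varphi\|_{L^2}^{\alpha}\le CE\ell^{2-\alpha}.
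\]
We combine these two bounds with \eqref{est:a0}, \eqref{est:ell} and $\alpha-\beta\le\mu\delta/2$ to obtain
\[
E\ge C^{-1}2^j\ell^{\alpha-\beta}\ge C^{-1}2^{\mu H}e^{-\mu H/4}.
\]
Since $\log2-\frac14>\frac13$, this is at least $e^{\mu H/3}$ for $H$ large.
\end{proof}

\section{Analysis of the Relative Potential Energy}\label{sec:energy}
Let $\rho$ be a regular solution of mass at most $M$, with $\rho\le L$ on $[t_0,t_1]$. We apply the definitions of Section \ref{sec:static} to $f=\rho(t)$, so that $a,H,D,E$ now depend on time. We abbreviate $G(\rho(t,y))$ to $G(y)$. The \emph{relative potential energy} is
\[
\calW(t)=\iint k(x_2-y_2)\,\rho(t,x)\,G(y)\,dx\,dy,\qquad k(s)=\int_0^sw(\sigma)\,d\sigma .
\]
The function $k$ is odd, and it is bounded uniformly in $L$ because $\beta<1$. Hence $|\calW|\le C$. Moreover, $k'=w$ and $k''=w'$ are bounded by $C(L)$.

We differentiate $\calW$ using \eqref{eq:main} for $\rho$ and \eqref{eq:renorm} for $G$, and integrate by parts:
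\begin{equation}\label{eq:dW}
\begin{split}
\calW'={}&\iint w(x_2-y_2)\big(b_2(x)-b_2(y)\big)\rho(x)G(y)\,dx\,dy\\
&+2\iint w'(x_2-y_2)\rho(x)G(y)\,dx\,dy+\iint k(x_2-y_2)\rho(x)\Sigma(y)\,dx\,dy.
\end{split}
\end{equation}
Here $\Sigma$ is the right side of \eqref{eq:renorm} for $F=G$. A computation shows that $|G''(s)|\le4(1+s)^{-2}$ and $|sG'(s)-G(s)|\le1$, so $\|\Sigma\|_{L^1}\le4D+2M$. We insert $b_2=-g\calK\rho+\p_2c$ and use \eqref{est:drift}. This gives
\begin{equation}\label{est:dW}
\calW'\le-gI_1+gI_2+C(L)(1+D),
\end{equation}
where
\[
I_1=\langle a^2\rho,\calK\rho\rangle,\qquad I_2=\langle BG,\calK\rho\rangle,\qquad B(y_2)=\int w(x_2-y_2)\rho(x)\,dx.
\]
The term $I_1$ comes from the fall of the cells, and $I_2$ from the motion of the halo. Both must be estimated uniformly in $L$.

\subsection{Control of the Main Term}
\begin{lem}\label{lem:I1}
$|I_1-E|\le CD$.
\end{lem}
\begin{proof}
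Since the kernel of $\calK$ is even, we have the localization formula (compare \cite{LY})
\[
\langle a^2\rho,\calK\rho\rangle-\langle a\rho,\calK(a\rho)\rangle=\frac12\iint\big(a(x_2)-a(y_2)\big)^2\calK(x-y)\rho(x)\rho(y)\,dx\,dy.
\]
For $\alpha=0$, the multiple of the identity cancels on the left, and the formula follows by passing to the limit in truncated kernels. By Lemma \ref{lem:holder} and \eqref{est:kernel}, the integrand is at most $CD\rho(x)\rho(y)$ in absolute value.
\end{proof}

\subsection{Control of the Halo Term}
\begin{lem}\label{lem:I2}
$|I_2|\le C(1+H)$.
\end{lem}
\begin{proof}
\textbf{Case 1: $\alpha=0$.} Here $\beta=0$, so $B\le M$. The function $h=BG/M$ satisfies $0\le h\le1$ and $\|h\|_{L^1}\le M$. By \eqref{est:CZ}, $\|\calK h\|_{L^n}^n\le(Cn)^nM$ for all integers $n\ge2$. Let $\Psi(s)=e^s-1-s$. Summing the power series, we find $\theta=\theta(M)>0$ such that $\int\Psi(\theta|\calK h|)\,dx\le M$. Young's inequality $\rho s\le\Psi(s)+\rho\log(1+\rho)$ now gives
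\[
|I_2|=M|\langle\calK h,\rho\rangle|\le\frac M\theta(M+H).
\]

\noindent\textbf{Case 2: $0<\alpha\le1$.} Here $\beta<\alpha$. By \eqref{est:kernel} and the definition of $B$,
\[
|I_2|\le CM^2\sup_{x\in\R^2,\,z\in\R}\int w(z-y_2)\,G(y)\,|y-x|^{\alpha-2}dy.
\]
Put $\sigma=(\alpha-\beta)/2$. In the region $|y-x|\le1$ we use $G\le1$ and
\[
w(z-y_2)|y-x|^{\alpha-2}\le|y_1-x_1|^{\sigma-1}\cdot|y_2-x_2|^{\alpha-\sigma-1}|y_2-z|^{-\beta}.
\]
The first factor is locally integrable in $y_1$. The product of the other two is at most $|y_2-x_2|^{\sigma-1}+|y_2-z|^{\sigma-1}$. So this region contributes at most $C$.

In the region $|y-x|>1$ we apply H\"older's inequality with an exponent $q>1$ such that $q\beta<1$. We have $\|G\|_{L^{q'}}\le C$, and
\[
\int_{|y-x|>1}w(z-y_2)^q|y-x|^{(\alpha-2)q}dy\le\|w\|_{L^q(\R)}^q\int_\R\max\{1,|s|\}^{(\alpha-2)q}ds\le C,
\]
because $(2-\alpha)q>1$.
\end{proof}

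\subsection{Proof of the Mass-Shedding Property}
\begin{proof}[Proof of Proposition \ref{prop:shed}]
Under the scaling \eqref{eq:scaling}, $\Phi_\kappa$ and $H_\kappa$ become $\Phi_1$ and $H_1=H$. We may therefore assume $\kappa=1$. By \eqref{est:dW} and Lemmas \ref{lem:I1} and \ref{lem:I2}, there is $C_2=C_2(M,\alpha)$ such that
\begin{equation}\label{est:dW2}
g^{-1}\calW'\le-E+C_2(1+D+H),
\end{equation}
provided that $g\ge g_*:=\max\{1,C(L)\}$, with $C(L)$ the constant in \eqref{est:dW}.

Integrating \eqref{eq:renorm} with $F(s)=s-\log(1+s)$ gives
\[
\Phi_1'=-D+\int\rho\Big(\log(1+\rho)-\frac\rho{1+\rho}\Big)dx\le-D+H.
\]
Let $\eta=1/(4C_2)$. Adding $\eta$ times \eqref{est:dW2} and then using \eqref{est:static}, we find
\[
\frac d{dt}\Big(\Phi_1+\frac\eta g\calW\Big)\le-\frac34(D+\eta E)+\frac54H+\frac14\le-H+C.
\]
Here neither $\eta$ nor $C$ depends on $L$. We integrate over $[t_0,t_1]$ and use $|\calW|\le C$ to obtain \eqref{est:shed}.
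\end{proof}

\section{The Periodic Case}\label{sec:torus}
\begin{proof}[Proof of Theorem \ref{thm:torus}]
The scaling \eqref{eq:scaling} takes $\T^2$ to $\T_P^2=(\R/P\Z)^2$ with $P=2\pi\sqrt\kappa$. We check that Proposition \ref{prop:criterion} holds when $T-t\le1$, and that Proposition \ref{prop:shed} holds when, in addition to its hypotheses, $\kappa\ge\kappa_*(L,M,\alpha)$. Throughout, $|\cdot|$ is the periodic distance.

\medskip\noindent\textbf{Step 1: Kernels and identities.} Near the origin, the kernels on $\T^2$ differ from the planar ones by bounded functions, and elsewhere they are bounded. Also \eqref{est:CZ} transfers to $\T^2$; see \cite[Chapter VII]{SW}. By scaling, \eqref{est:kernel}, \eqref{est:CZ} and \eqref{est:drift} hold on $\T_P^2$ uniformly in $P$. For convex $F$ with $F(0)=0$ we have $sF'-F\ge0$, so the term containing $\rho_m$ in \eqref{eq:renorm} has a favorable sign. For $F=G$, the bound on $\|\Sigma\|_{L^1}$ already allows for this term.

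\medskip\noindent\textbf{Step 2: The regularity criterion.} After rescaling $T-t\le1$ to $1$, the period is at least $2\pi$. The Gagliardo-Nirenberg, Nash and Ladyzhenskaya inequalities then hold with universal constants if $\|\nabla h\|_{L^2}^2$ is replaced by $\|\nabla h\|_{L^2}^2+\|h\|_{L^2}^2$. This only adds $Cy$ and $Cy_q$ to the differential inequalities in Section \ref{sec:lwp}.

\medskip\noindent\textbf{Step 3: The Trudinger-type inequality.} Define $w$ on $\R/P\Z$ by \eqref{def:a}, and form dyadic squares by repeatedly bisecting $\T_P^2$. The proof of Lemma \ref{lem:holder} applies for $h\le P/2$. In the proof of Proposition \ref{prop:static}, every square has side at most $1$, and the support of $\varphi$ has diameter at most $C$. That proof is therefore unchanged once $P\ge C$.

\medskip\noindent\textbf{Step 4: The relative potential energy.} Let $\bar w\le C/P$ be the mean of $w$, and put $k(s)=\int_0^s(w-\bar w)$. This function is periodic, odd, and bounded uniformly in $L$ and $P$. The right side of \eqref{eq:dW} acquires the single extra term
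\[
-\bar w\iint\big(b_2(x)-b_2(y)\big)\rho(x)G(y)\,dx\,dy.
\]
Since $G\le\rho$, \eqref{est:drift} bounds it by $C(L)(1+g)/P$. This is at most $g$ when $g\ge1$ and $P\ge2C(L)$. Lemmas \ref{lem:I1} and \ref{lem:I2} hold with the same proofs, the $y$-integral in Case 2 being taken over the period cell centered at $x$. So \eqref{est:dW2} holds with $C_2$ increased by $1$, and \eqref{est:shed} follows.

\medskip\noindent\textbf{Step 5: Conclusion.} Repeat the proof of Theorem \ref{thm:plane} with $N_g+1$ in place of $N_g$. Now $N\ge\Gamma$, so a larger choice of $\Gamma_0$ also ensures $\tau_J\le1$ and $\kappa_J\ge\kappa_*$. These are the two extra hypotheses needed above.
\end{proof}

\section{Discussions}\label{sec:disc}
\begin{enumerate}
\item For $1<\alpha<2$, Proposition \ref{prop:sharp} rules out a bound like \eqref{est:main}, but it does not produce a singularity. We expect blowup from concentrated data of supercritical mass in that range, and also for $\alpha=1$ with small $|g|$. Neither is proved here.
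\item The constants in Theorems \ref{thm:plane} and \ref{thm:torus} grow very quickly with $M$. Their true dependence on the mass is unknown.
\item Identity \eqref{eq:renorm} uses the elliptic equation for $c$ in an essential way. Our argument does not cover an attractant that solves a parabolic equation and is itself carried by the flow.
\end{enumerate}

\appendix
\section{Appendix}
\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\rho_*$ be a fixed centered Gaussian of mass $M$. Put $\gamma=\frac{M^2}{2\pi}-4M>0$ and $T_*=\frac4\gamma\int|x|^2\rho_*\,dx$. We claim that there is $\theta=\theta(A,M,\alpha)>0$ such that, if $|g|\le\theta$, the solution with datum $\rho_*$ satisfies $t\|\rho(t)\|_{L^\infty}>2A$ at some time $t<T_*$.

Suppose that the solution has no such time. By Theorem \ref{thm:lwp}, it then exists on $[0,T_*)$ and is bounded there by $C(A)$. Let $m_2=\int|x|^2\rho\,dx$. The virial identity, justified as usual by cutting off $|x|^2$, together with \eqref{est:drift} gives
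\[
m_2'=-\gamma+2\int\rho\,x\cdot u\,dx\le-\gamma+C(A)|g|\sqrt{m_2}.
\]
If $\theta$ is small, then $m_2'\le-\gamma/2$ as long as $m_2\le m_2(0)$. So $m_2$ becomes negative before time $T_*$, which is impossible. This proves the claim.

Now let $g\neq0$ be given, and let $\lambda>0$ satisfy $|g|\lambda^{\alpha-1}\le\theta$. By \eqref{eq:scaling} with $\kappa=\lambda^{-2}$, the solution with datum $\lambda^{-2}\rho_*(x/\lambda)$ satisfies $\|\rho(t)\|_{L^\infty}>2A/t$ at some $t<T_*\lambda^2$. Hence $Z\ge A/(T_*\lambda^2)$. For $\alpha<1$ we take $\lambda=(|g|/\theta)^{1/(1-\alpha)}$. For $\alpha>1$ we let $\lambda\to0$.
\end{proof}

\end{document}
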